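\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[centering]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\vep}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\nt}{\nabla^{\top}}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\dvt}{\operatorname{div}^{\top}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}

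\begin{document}
\title{Ricci flow of almost hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are absolute constants $\vep_0$ and $C_0$ such that if the sectional curvatures of a complete three-manifold lie within $\vep\le\vep_0$ of $-1$, then its normalized Ricci flow exists for all time and its curvatures remain within $C_0\vep$ of $-1$. Nothing is assumed about volume, diameter, injectivity radius or behavior at infinity, and the universal cover need not be quasi-isometric to hyperbolic space. The main step is the construction of a Schr\"odinger operator, with potential polynomial in the curvature, for which a lower spectral bound is preserved by the flow. Passing to limit operators converts this into a pointwise bound. As an application, the flow of every sufficiently pinched metric of finite volume converges to a complete hyperbolic metric through negatively curved metrics.
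\end{abstract}

\maketitle

\section{Introduction}

A uniform estimate on a manifold of bounded geometry can often be proved by supposing that it fails, recentering at the worst points, and taking a limit. Bahuaud, Guenther, Isenberg and Mazzeo \cite{BGIM} use this scheme to prove resolvent estimates on H\"older spaces, and hence short-time wellposedness of geometric flows. Two facts drive their argument: spectral information passes from an operator to its pointed limits, and the limiting equation satisfies a Liouville theorem. In this paper we use the same two facts to control a nonlinear flow for infinite time.

The problem is the negatively curved counterpart of Hamilton's theorem \cite{Ham82} on three-manifolds of positive Ricci curvature. Suppose that the sectional curvatures of $(M^3,g_0)$ are close to $-1$, and consider the normalized Ricci flow
\begin{equation}\label{flow}
\partial_t g=-2(\Ric+2g),\qquad g(0)=g_0 .
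\end{equation}
Is there a universal degree of pinching which keeps this flow nonsingular and negatively curved, and makes it converge when $M$ is closed? The tensor maximum principle does not decide this, because the reaction terms push the curvature \emph{away} from constant negative curvature. The lack of a preserved negativity condition was one motivation for the cross curvature flow of Chow and Hamilton \cite{CH}.

The known convergence theorems all have a global hypothesis. In the pinching theorems of Min-Oo \cite{MinOo} and Ye \cite{Ye}, which are the closest to ours, the required smallness depends on quantities such as diameter or volume. Another group of results concerns metrics near a given hyperbolic metric. For closed and finite volume manifolds see \cite{KY,Bam14,JVP}; the size of the neighborhood there depends on the manifold. For hyperbolic space see \cite{LY,SSS,Bam15,BGIM2}, where the perturbation must decay or be integrable. Hamenst\"adt and J\"ackel \cite{HJ}, following Tian, produce hyperbolic metrics by an elliptic method, under an additional integral condition on $\Ric+2g$. Perelman's work \cite{Per1,Per2} shows that a closed negatively curved three-manifold is hyperbolic, but it excludes neither surgeries nor the appearance of positive curvature along the way. In higher dimensions some global hypothesis is unavoidable. Gromov and Thurston \cite{GT} found arbitrarily pinched closed manifolds of every dimension $n\ge4$ with no hyperbolic metric. Farrell and Ontaneda \cite{FO} showed that for $n>10$ no pinching constant makes the flow converge, continuously in the initial metric, to a negatively curved Einstein metric. To our knowledge the three-dimensional question has remained open. Our main result settles it.

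\begin{maintheorem}\label{thmA}
There are absolute constants $\vep_0>0$ and $C_0$ with the following property. Let $(M^3,g_0)$ be a complete Riemannian manifold with $|\sec_{g_0}+1|\le\vep\le\vep_0$. Then the complete solution of \eqref{flow} with bounded curvature exists for all $t\ge0$, and
\[
|\sec_{g(t)}+1|\le C_0\vep\qquad\text{on } M\times[0,\infty).
\]
\end{maintheorem}

The pinching need not improve with time. The homogeneous metrics
\begin{equation}\label{soliton}
dr^2+e^{2\kappa_1r}dx_1^2+e^{2\kappa_2r}dx_2^2,\qquad \kappa_1^2+\kappa_2^2=2,
\end{equation}
move under \eqref{flow} by diffeomorphisms, and they are as pinched as we like when $(\kappa_1,\kappa_2)$ is near $(1,1)$. If $\kappa_1\ne\kappa_2$ they are not quasi-isometric to $\HH^3$ \cite{Pansu}. Thus there is in general no hyperbolic background to perturb from, and no decay with which to absorb nonlinear errors.

The proof uses these solitons as barriers, in a spectral sense. Put $E=\Ric+2g$, and suppose that $E$ has size at most $S$ on some time interval. On the universal cover we construct a potential $V$, equal to leading order to a negative definite quadratic form in $E/S$, such that the bottom of the spectrum of $-\Delta+V$ cannot cross the value which it takes on a chosen soliton. The derivative of this spectral quantity is an integral against a ground state. We expand the integrand along a foliation by horospheres. Its quadratic part is coercive, by the Bianchi identity. Its linear part reduces, after integration by parts, to just two functionals, and we cancel these by adding to $V$ multiples of $\tr E$ and $\det E$.

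A spectral bound controls only averages of $|E|^2$, and it is here that we use the method of \cite{BGIM}. If Theorem~\ref{thmA} failed, pointed limits of $E/S$ would give a nonzero bounded ancient solution of the linearized flow on $\HH^3$. The limit operator inherits the spectral bound, and a Liouville theorem gives a contradiction. Since this step uses compactness, we obtain no numerical value for $\vep_0$.

The idea of following the bottom of the spectrum of a Schr\"odinger operator along the Ricci flow is due to Perelman \cite{Per1}; see also \cite{Cao}. Our two coercivity estimates are related to the Bakry--\'Emery calculation \cite{BE} and to Koiso's Weitzenb\"ock formula \cite{Koiso}. The neutral modes tangent to the family \eqref{soliton} are the cusp deformations whose importance was shown by Bamler \cite{Bam14,Bam15}.

Once pinching is preserved, an $L^2$ argument of the kind used by Ye gives convergence.

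\begin{maintheorem}\label{thmB}
There are absolute constants $\vep_1>0$ and $C$ such that if $(M^3,g_0)$ is complete, has finite volume, and satisfies $|\sec_{g_0}+1|\le\vep\le\vep_1$, then $g(t)$ converges to a complete hyperbolic metric $g_\infty$, smoothly and exponentially fast on compact sets. For every nonzero $X\in T_xM$,
\[
\left|\log\frac{g_\infty(X,X)}{g_0(X,X)}\right|\le C\vep\left(1+\log\frac{\vol_{g_0}M}{\vol_{g_0}B_{g_0}(x,1)}\right).
\]
\end{maintheorem}

The flow also acts on families. For a closed manifold $M$, let $\mathcal P_\vep(M)$ be the space of metrics with $|\sec+1|\le\vep$, with the smooth topology.

\begin{maintheorem}\label{thmC}
If $M^3$ is closed and orientable and $\vep\le\vep_1$, then the inclusion $\mathcal P_\vep(M)\subset\mathcal P_{C_0\vep}(M)$ is null-homotopic whenever $\mathcal P_\vep(M)$ is nonempty.
\end{maintheorem}

Section~\ref{sec:bg} collects the equations we need and proves the Liouville theorem. In \S\ref{sec:proof} we state the spectral barrier and deduce Theorem~\ref{thmA} from it. The barrier is constructed in \S\ref{sec:barrier}, and Theorems~\ref{thmB} and~\ref{thmC} are proved in \S\ref{sec:app}.

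\section{Background}\label{sec:bg}

\subsection{The normalized Ricci flow}
We write $\Delta=\tr\nabla^2$ and $\Box=\partial_t-\Delta$, and identify symmetric tensors with endomorphisms. The letters $c,C$ denote positive absolute constants. Set
\[
E=\Ric+2g,\qquad s=\tr E .
\]
The plane with unit normal $n$ has sectional curvature $-1+\frac12s-E(n,n)$, so $|E|$ is comparable to $\max|\sec+1|$. Along \eqref{flow} the endomorphism $E$ satisfies
\begin{equation}\label{evolE}
\Box E=2E-2sI+E*E,\qquad \dv E=\tfrac12\,ds ,
\end{equation}
where $*$ denotes a contraction with universal coefficients. Moreover
\begin{equation}\label{evols}
\Box s=-4s+2|E|^2,\qquad
\Box|E|^2=-2|\nabla E|^2+4|E|^2-4s^2+E*E*E .
\end{equation}
For any invariant polynomial $G$, the function $\Box G(E)$ is a universal polynomial in $E$ and $\nabla E$. In this sense it is defined for a single metric.

A complete metric of bounded curvature has a unique complete flow of bounded curvature, which continues as long as the curvature stays bounded \cite{Shi,CZ}. Let $m(t)=\sup_M|E(t)|$. While $m\le1$, the maximum principle and interior estimates for \eqref{evolE}, viewed as a linear system for $E$, give
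\begin{equation}\label{short}
m(t)\le e^{Ct}m(0),\qquad
\sup_M|\nabla^kE(t)|\le C_k\sup_{[t-1,t]}m\quad(t\ge1).
\end{equation}

\begin{definition}
A metric on a three-manifold $M$ is \emph{$S$-pinched} if $M$ is complete and simply connected, $|E|+|\nabla E|\le S$, and every covariant derivative of $E$ is bounded.
\end{definition}

We always take $S$ small, so such a metric has negative curvature and infinite injectivity radius.

\subsection{Horospheres}
Let $r$ be a smooth function with $|\nabla r|=1$, and put $\nu=\nabla r$. Its level surfaces have shape operator $B=\nabla\nu|_{\nu^\perp}$, mean curvature $H=\tr B$ and Gauss curvature $K$. Let $\hn$ be the connection on $\RR\nu\oplus\nu^\perp$ obtained by discarding the off-diagonal part of $\nabla$. A prime denotes $\hn_\nu$, while $\nt$ and $\dvt$ are the derivative and divergence along the level surfaces. A superscript $\circ$ denotes the trace-free part on $\nu^\perp$. Set
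\[
\sigma=E(\nu,\nu),\quad p=E(\nu,\cdot)|_{\nu^\perp},\quad T=E|_{\nu^\perp},\quad \tau=\tr T,\qquad
a=|B|^2-2,\quad b=|B^\circ|^2 .
\]
Then $H^2=4+2a-2b$. The Riccati equation is
\begin{equation}\label{riccati}
B'+B^2=I-T^\circ-\tfrac12\sigma I .
\end{equation}
Together with the Gauss and Codazzi equations it gives
\begin{equation}\label{structure}
\begin{gathered}
T^\circ=-(B^\circ)'-HB^\circ,\qquad \sigma=-H'-a,\\
\tau=2b-2a-H'+2K,\qquad p=\dvt B-\nt H .
\end{gathered}
\end{equation}
We have $\nabla_\nu E=E'$, and for $X,Y,W$ orthogonal to $\nu$,
\begin{equation}\label{nablaE}
\begin{aligned}
(\nabla_XE)(\nu,\nu)&=X\sigma-2p(BX),\\
(\nabla_XE)(\nu,Y)&=(\nt_Xp)(Y)-(T-\sigma I)(BX,Y),\\
(\nabla_XE)(Y,W)&=(\nt_XT)(Y,W)+B(X,Y)p(W)+B(X,W)p(Y).
\end{aligned}
\end{equation}
The contracted Bianchi identity therefore reads
\begin{equation}\label{bianchi}
\begin{aligned}
\dvt T^\circ&=\tfrac12\nt\sigma-p'-Hp-Bp,\\
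\dvt p&=\tfrac12s'-\sigma'-H\sigma+\tfrac12H(\tau-2b)-\tfrac12b'=K'+HK .
\end{aligned}
\end{equation}
Finally, a tensor $A$ on $\nu^\perp$ satisfies the commutation rule
\begin{equation}\label{commute}
(\nt A)'(X)=\nt_X(A')-\nt_{BX}A+(p*A)(X).
\end{equation}

\begin{lemma}\label{horo}
An $S$-pinched manifold carries a smooth function $r$ with $|\nabla r|=1$ such that $|B-I|+|\hn B|\le CS$ and all derivatives of $B$ are bounded. Moreover
\begin{equation}\label{Bineq}
\tfrac12\big(|\hn B|^2\big)'+|\hn B|^2\le C|\hn B|\,\big(|\hn E|+|p|\big).
\end{equation}
\end{lemma}

\begin{proof}
First let $r$ be the distance from a point $o$. For $r\ge1$, Hessian comparison gives $B\ge\frac12I$ and $|B-I|\le C(S+e^{-r})$. Differentiating \eqref{riccati} and using \eqref{commute} gives \eqref{Bineq}. Each higher derivative of $B$ obeys a similar damped inequality, whose source involves only curvature and lower derivatives of $B$. The values on $r=1$ are bounded independently of $o$. Integration along radial geodesics now bounds every derivative, and gives $|\hn B|\le CS+C(g)e^{-r}$. Let $o$ tend to infinity, subtract constants from $r$, and take a smooth subsequential limit.
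\end{proof}

We fix such a function on each $S$-pinched manifold, and collect into one vector the quantities
\[
\cD=(a,\ K,\ \hn B,\ \hn E).
\]
By \eqref{structure} and \eqref{nablaE},
\[
|B^\circ|+|\cD|\le CS,\qquad |p|+|\sigma|+|\tau-2b|\le C|\cD|,\qquad |b'|\le CS|\cD| .
\]

\subsection{The homogeneous solitons}
The metric \eqref{soliton} has $B=\operatorname{diag}(\kappa_1,\kappa_2)$ and $\cD=0$. Its flow is
\[
dr^2+\textstyle\sum_i e^{2\kappa_ir-2(2-H\kappa_i)t}\,dx_i^2 ,
\]
so every $G(E)$ is constant in space and time. These metrics belong to the class of solvsolitons \cite{Lauret}. Every small $B^\circ$ occurs, and we regard $\cD$ as the deviation from this family.

Equations \eqref{structure} and \eqref{nablaE} express $E$ and $\nabla E$ as analytic $O(2)$-equivariant functions of $(B^\circ,\cD)$. In the next definition the components of $(B^\circ,\cD)$ are treated as independent variables.

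\begin{definition}
A \emph{null function} is a real analytic $O(2)$-invariant function $F(B^\circ,\cD)$, defined near the origin, with $F(B^\circ,0)=0$. It is \emph{cubic} if its Taylor series at the origin has no terms of degree less than three.
\end{definition}

The solitons show that $\Box G(E)$ is null for every invariant polynomial $G$.

\begin{lemma}\label{taylor}
A null function has the form $F=\sum_jF_j(b)\ell_j+O(|\cD|^2)$, where the $F_j$ are analytic and the $\ell_j$ are
\begin{equation}\label{forms}
a,\quad H',\quad \sigma',\quad \tau',\quad K,\quad b',\quad \dvt p,\quad \langle B^\circ,\nt p\rangle,\quad \langle B^\circ,T'\rangle .
\end{equation}
If $F$ is cubic, then every $F_j(0)=0$ and the remainder is $O(S|\cD|^2)$.
\end{lemma}

\begin{proof}
Expand to first order in $\cD$. The element $-I\in O(2)$ fixes $B^\circ$, so the components of $\cD$ of odd rank do not appear. This leaves the scalars $a,K,\sigma'$ and the two-tensors $B',T',\nt p$, with coefficients depending equivariantly on $B^\circ$. Take $B^\circ=\operatorname{diag}(k,-k)$. Reflection in an axis shows that a tensor coefficient is diagonal. Rotation by $\pi/2$ shows that its trace is even in $k$ and its trace-free part is odd, and that scalar coefficients are even. Since $b=2k^2$, this gives the expansion. The last assertion holds because each $\ell_j$ has degree at most two.
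\end{proof}

\subsection{The linearized flow on hyperbolic space}
The linearization of \eqref{evolE} has nonzero bounded stationary solutions, as one sees by differentiating the family \eqref{soliton}. A spectral condition eliminates them.

\begin{prop}\label{liouville}
Let $h$ be a symmetric two-tensor on $\HH^3\times(-\infty,0]$, bounded together with its derivatives, such that
\[
\Box h=2h-2(\tr h)I,\qquad \dv h=\tfrac12\,d\tr h .
\]
Suppose that for some $\eta>0$, all $t\le0$ and all $\varphi\in C_c^\infty(\HH^3)$,
\begin{equation}\label{hardy}
\eta\int|h(t)|^2\varphi^2\,dV\le\int\big(|\nabla\varphi|^2-\varphi^2\big)\,dV .
\end{equation}
Then $h=0$.
\end{prop}

\begin{proof}
The trace is a bounded ancient solution of $\Box\tr h=-4\tr h$, so it vanishes, and $\dv h=0$. Write the metric as $dr^2+e^{2r}dx^2$. In this proof $\sigma,p,T$ denote the components of $h$ in the frame $\partial_r,e^{-r}\partial_{x_i}$. By \eqref{nablaE},
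\[
e^{-r}\partial_ip_i=-(\partial_r+3)\sigma,\qquad e^{-r}\partial_jT_{ij}=-(\partial_r+3)p_i .
\]
Using $\Delta\nu=-2\nu$ and $\dv h=0$, we also find $(\Delta h)(\nu,\nu)=\Delta\sigma+4\sigma'+6\sigma$. These identities give
\[
\Box(e^{2r}\sigma)=0,\qquad (\partial_r+1)(\partial_r+2)(e^{2r}\sigma)=\partial_i\partial_jT_{ij}.
\]
Fix $\zeta\in C_c^\infty(\RR^2)$, and let $u=\zeta\star(e^{2r}\sigma)$, where $\star$ is convolution in $x$. Then $\Box u=0$. Since $u$ and $u'$ are $O(e^{2r})$,
\begin{equation}\label{urep}
u(x,r,t)=\int_0^\infty(e^{-y}-e^{-2y})\,(\partial_i\partial_j\zeta\star T_{ij})(x,r-y,t)\,dy .
\end{equation}
In particular $u$ is bounded.

For $\varphi=e^{-r}\chi$, the right side of \eqref{hardy} equals $\int(\chi_r^2+e^{-2r}|\chi_x|^2)\,dx\,dr$. Take for $\chi$ the product of a cutoff to a unit disk in $x$ and a cutoff to $[0,N]$ in $r$, and let $N\to\infty$. It follows that $\int_0^\infty\int_{|x-x_0|\le1}|h|^2\,dx\,dr$ is bounded uniformly in $x_0$ and $t$. By \eqref{urep} and the bound $u=O(e^{2r})$,
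\[
\sup_{x,t}\int_\RR u(x,r,t)^2\,dr<\infty .
\]

Fix a point $z$, and let $R$ be the distance from $z$. For $L\ge1$ the heat kernel at time $L$ satisfies
\[
(4\pi L)^{-3/2}\frac{R}{\sinh R}\,e^{-L-R^2/4L}\le CL^{-1/2}e^{-2R},
\]
and $e^{-2R}dV\le C(z)(1+|x|^2)^{-2}dx\,dr$. Hence
\[
u(z,t)^2\le CL^{-1/2}\int e^{-2R}u(\cdot,t-L)^2\,dV\longrightarrow0\qquad(L\to\infty).
\]
As $\zeta$ was arbitrary, $h(\nu,\nu)=0$. Every unit vector is the value of $\nu$ in some system of horospherical coordinates, so $h=0$.
\end{proof}

\section{Preservation of pinching}\label{sec:proof}

We first describe the barrier. It depends on two absolute constants $\gamma\ge1$ and $\eta>0$, on numbers $\delta\in(0,1]$ and $S>0$, and on a vector $\alpha\in\RR^2$. Put
\[
\beta=\eta S^{-2},\qquad b_*=\delta S^2,\qquad \Psi=|E|^2+\gamma s^2,
\]
and define
\begin{equation}\label{V}
V=\alpha_1s+\alpha_2\,b_*^{-1}\det E-\beta\Psi,\qquad
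\lambda(g)=\inf\operatorname{spec}_{L^2}(-\Delta+V).
\end{equation}
On the soliton with $|B^\circ|^2=b$ we have $s=2b$, $|E|^2=4b$ and $\det E=0$. There the constant $\frac14H^2+V$ equals
\[
\Lambda(b)=1-\tfrac12b+2\alpha_1b-4\beta(b+\gamma b^2).
\]
The level of the barrier is $\lambda_*=\Lambda(b_*)$.

\begin{prop}\label{barrier}
The constants $\gamma$ and $\eta$ can be chosen so that the following holds. For each $\delta\in(0,1]$ and all sufficiently small $S$ there is a vector $\alpha=\alpha(\delta,S)$, bounded as $S\to0$, with this property: if $g(t)$, $t_0\le t\le t_1$, is a solution of \eqref{flow} by $S$-pinched metrics, with each $\nabla^kE$ bounded uniformly in $t$, and $\lambda(g(t_0))>\lambda_*$, then $\lambda(g(t))>\lambda_*$ on $[t_0,t_1]$.
\end{prop}

This is proved in \S\ref{sec:barrier}. For fixed $\delta$ and $S\to0$, we have
\begin{equation}\label{limits}
\lambda_*\to1-4\eta\delta,\qquad \sup|V+\beta\Psi|\to0,
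\end{equation}
uniformly over $S$-pinched metrics. We also recall that, by the comparison theorems of McKean \cite{McKean} and Cheng \cite{Cheng}, an $S$-pinched metric satisfies
\begin{equation}\label{bottom}
|\inf\operatorname{spec}(-\Delta)-1|\le CS .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmA}]
It suffices to prove an a priori bound $m(t)\le Cm(0)$ when $m(0)$ is small, since the flow then exists for all time. We may pass to the universal cover. If there is no such bound, there are flows $g_j(t)$ on simply connected manifolds, with $0<m_j(0)\le j^{-2}$, for which $m_j$ reaches the value $j\,m_j(0)$ at a first time $t_j$.

By \eqref{short}, $t_j\to\infty$, and for an absolute constant $C_1$ the metrics $g_j(t)$, $1\le t\le t_j$, are $S_j$-pinched with
\[
S_j=C_1\,j\,m_j(0)\to0 .
\]
Also $m_j(1)/S_j\to0$. Fix $\delta$, and let $V_j$ be the potential supplied by Proposition~\ref{barrier} for $(\delta,S_j)$. At time $1$ it tends uniformly to zero, so $\lambda(g_j(1))\to1$ by \eqref{bottom}. The proposition therefore applies for large $j$. With \eqref{limits} it yields
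\begin{equation}\label{specj}
\int\big(|\nabla\varphi|^2-\eta S_j^{-2}|E_j|^2\varphi^2\big)\,dV\ge(1-5\eta\delta)\int\varphi^2\,dV
\end{equation}
for every compactly supported $\varphi$ and every $t\in[1,t_j]$.

Choose $x_j$ with $|E_j(x_j,t_j)|\ge S_j/(2C_1)$. By Hamilton's compactness theorem \cite{Ham95}, a subsequence of the pointed flows $(g_j(t_j+t),x_j)$ converges smoothly on compact subsets of space and of $(-\infty,0]$. The limit has $E=0$ and infinite injectivity radius, so it is the static space $\HH^3$. By \eqref{short}, the tensors $E_j/S_j$ subconverge smoothly to a tensor $h\ne0$, bounded with all its derivatives. By \eqref{evolE}, $h$ satisfies the equations of Proposition~\ref{liouville}.

A compactly supported function on $\HH^3$ can be transplanted to the $j$th manifold for large $j$. Thus \eqref{specj} passes to the limit operator $-\Delta-\eta|h(t)|^2$. The tensor $h$ does not depend on $\delta$, so we may let $\delta\to0$ and obtain \eqref{hardy}. Hence $h=0$, a contradiction.
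\end{proof}

\section{The spectral barrier construction}\label{sec:barrier}

We now prove Proposition~\ref{barrier}. Almost all of the argument concerns a single $S$-pinched metric. Because $\lambda(g)$ is defined without reference to the horospheres, we never differentiate them in time.

Until we specialize to \eqref{V}, the potential $V$ may be any smooth function with bounded derivatives and $\|V\|_{C^1}\le\frac1{10}$, and $\lambda$ is the bottom of the spectrum of $-\Delta+V$. All constants in this part are absolute.

\medskip
\noindent{\bf Approximate ground states.}
The number $\lambda$ need not be an eigenvalue. Given a small $\iota>0$, take a compactly supported function with Rayleigh quotient below $\lambda+\iota/2$. Let $0\le\chi\le1$ be a smooth compactly supported cutoff, equal to $1$ on its support, with $\|\chi\|_{C^2}\le C$. The essential spectrum of $-\Delta+V-\iota\chi$ lies in $[\lambda,\infty)$, while the bottom of its spectrum lies in $[\lambda-\iota,\lambda-\iota/2]$. This operator therefore has a positive eigenfunction $\phi=e^{-f/2}$ of unit $L^2$ norm. Thus
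\begin{equation}\label{ground}
(-\Delta+V)\phi=\tilde\lambda\phi,\qquad \|\tilde\lambda-\lambda\|_{C^2}\le C\iota,
\end{equation}
for a smooth function $\tilde\lambda$. By the Harnack and Schauder estimates, $|\nabla f|\le C$ and all higher derivatives of $f$ are bounded.

\emph{In this section $\int$ denotes integration against the probability measure $e^{-f}dV$.} The metric is complete and all integrands are bounded with their derivatives, so we may integrate by parts freely. Decompose
\[
\nabla f=(H+\theta)\nu+Z,\qquad Z\perp\nu,
\]
and set
\[
\Phi=|Z|+|\hn Z|+|\nabla\theta|+\theta^2 .
\]
Note that $\Phi$ contains $\theta^2$, but not $|\theta|$. For a function $F$ and a tangential vector field $X$,
\begin{equation}\label{parts}
\int F'=\int\theta F,\qquad \int\dvt X=\int Z\cdot X .
\end{equation}
The symmetry of $\nabla^2f$ gives $\nt(H+\theta)=Z'+BZ$. Equation \eqref{ground} says that
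\begin{equation}\label{U}
U:=\tfrac14(\theta^2+|Z|^2)-\tfrac12(\theta'+\dvt Z)=V+\tfrac14H^2+\tfrac12H'-\tilde\lambda .
\end{equation}
The first expression gives $|U|\le C\Phi$. The second, with \eqref{bottom}, gives $|U|\le\frac12$. We shall also use
\begin{equation}\label{lap}
\begin{gathered}
\int\Delta F=\int\nabla f\cdot\nabla F=\int F\,(|\nabla f|^2-\Delta f),\\
|\nabla f|^2-\Delta f=H\theta-H'+2U+\tfrac12(\theta^2+|Z|^2).
\end{gathered}
\end{equation}

Integrals that are linear in $K$ are quadratically small:
\begin{equation}\label{Kest}
\Big|\int FK\Big|\le C\int|\cD|\,\big(|\nabla F|+|F|(\Phi+|\cD|)\big).
\end{equation}
Indeed, multiply $K'+HK=\dvt p$ by $G=F(H-\theta)/H^2$. Then \eqref{parts} gives
\[
\int F(1-\theta^2/H^2)K=\int\big(G'K+(GZ-\nt G)\cdot p\big),
\]
and \eqref{Kest} follows.

\medskip
\noindent{\bf Dissipation from the ground state.}

\begin{lemma}\label{groundlemma}
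We have
\[
\int\Delta U\ge c\int\Phi^2-C\int|\cD|^2,\qquad \Big|\int\theta U\Big|\le C\int(\Phi^2+|\cD|^2).
\]
\end{lemma}

\begin{proof}
Put $\dot Z=[\nu,Z]=Z'-BZ$, so that $(\dvt Z)'=\dvt\dot Z+Z\cdot\nt H$. Differentiating the first expression for $U$ and using \eqref{parts}, we obtain for any $F$
\begin{equation}\label{virial}
2\int FU'=\int\big(F'\theta'+\nt F\cdot\dot Z+FB(Z,Z)-FZ\cdot\nt H\big).
\end{equation}
The choice $F=1$ proves the second assertion. Since $Z$ is a gradient on each level surface, Bochner's formula there gives
\[
Z\cdot\nt\dvt Z=\dvt(\nt_ZZ)-|\nt Z|^2-K|Z|^2 .
\]
Combining this with $Z\cdot\nt\theta'=(Z\cdot\nt\theta)'-\dot Z\cdot\nt\theta$, we find
\begin{equation}\label{virial2}
2\int Z\cdot\nt U=\int\big(|\nt Z|^2+K|Z|^2+\dot Z\cdot\nt\theta\big).
\end{equation}

We now evaluate $\int\Delta U$ in two ways, writing $\approx$ for equality up to $C\int(S\Phi^2+\Phi|\cD|)$. Adding \eqref{virial2} to \eqref{virial} with $F=H+\theta$ gives
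\[
2\int\Delta U\approx\int\big(\theta'^2+2|Z'|^2+\theta|Z|^2+|\nt Z|^2\big)
\approx\int\big(|\nabla\theta|^2+|\hn Z|^2-|Z|^2\big).
\]
Here we used $\int\theta|Z|^2=2\int Z\cdot Z'$ and $\nt\theta=Z'+Z+O(S\Phi+|\cD|)$. On the other hand, $\int U(H\theta-H')=\int HU'$. So \eqref{lap}, and \eqref{virial} with $F=H$, give
\[
2\int\Delta U\approx\int\big(4U^2+U\theta^2+(2+U)|Z|^2\big).
\]
Add the two formulas, and use $4U^2+U\theta^2\ge-\frac1{16}\theta^4$ and $|U|\le\frac12$. Up to the same error,
\[
4\int\Delta U\ge\int\big(|\nabla\theta|^2+|\hn Z|^2+\tfrac12|Z|^2-\tfrac1{16}\theta^4\big).
\]
Finally $\int\theta^4=3\int\theta^2\theta'$ by \eqref{parts}, so $\int\theta^4\le9\int\theta'^2$. The right side is therefore at least $c\int\Phi^2$, and Young's inequality disposes of the error.
\end{proof}

\noindent{\bf Dissipation from the curvature.}
The function $-\Box|E|^2$ has no pointwise sign. After integration, however, its quadratic part controls $\cD$, up to terms involving the trace of $E$.

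\begin{lemma}\label{curvlemma}
There are an absolute constant $\gamma\ge1$ and a fixed cubic null function $F_*$ such that
\[
\int(-\Box\Psi-F_*)\ge c\int|\cD|^2-CS^2\int\Phi^2 .
\]
\end{lemma}

\begin{proof}
Put $\tilde\tau=\tau-2b$, $\tilde s=s-2b=\tilde\tau+\sigma$, and $\cT=(|\nabla s|^2+4\tilde s^2)^{1/2}$. By \eqref{evols}, $-\frac12\Box s^2$ and $\cT^2$ have the same Taylor polynomial of degree two. By \eqref{evols} and \eqref{nablaE}, so do $-\frac12\Box|E|^2$ and
\begin{multline*}
Q=|\hn E|^2-4p\cdot\nt\sigma+4p\cdot\dvt T-4\big\langle\nt p,\ T^\circ+(\tfrac12\tilde\tau-\sigma)I\big\rangle\\
+6|p|^2+4\sigma^2+2\tilde\tau^2 .
\end{multline*}
All four functions are null. Hence $F_*=-\Box\Psi-2Q-2\gamma\cT^2$ is a cubic null function.

To estimate $\int Q$, set
\[
\cN=\int|\cD|\,\big(\cT+S|\cD|+S\Phi+|\theta||\cD|\big),
\]
and write $F\simeq G$ if $|\int(F-G)|\le C\cN$. The terms involving $Z$ or $\theta$ which \eqref{parts} produces below are all bounded by $C\cN$. Let $q=\dvt T^\circ$, and let $P$ be the symmetric trace-free part of $\nt p$. At the cost of terms containing $\cT$, we may replace $\tilde\tau$ by $-\sigma$ and $\nabla\tau$ by $-\nabla\sigma$. One integration by parts then gives
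\begin{gather}
Q\simeq|\hn E|^2+8p\cdot q-12p\cdot\nt\sigma+6|p|^2+6\sigma^2,\label{Q1}\\
|\hn E|^2\simeq|(T^\circ)'|^2+|\nt T^\circ|^2+2|p'|^2+2|\nt p|^2+\tfrac32\sigma'^2+\tfrac32|\nt\sigma|^2 .\notag
\end{gather}

By \eqref{bianchi},
\[
q=\tfrac12\nt\sigma-p'-3p+O(S|\cD|),\qquad \dvt p=-\sigma'-3\sigma+O(\cT+S|\cD|).
\]
By \eqref{commute}, $\dvt(A')=(\dvt A)'+\dvt A+O(S|\cD|)$ for $A=p$ and $A=T^\circ$. Since $p\cdot p'\simeq0$ and $\sigma\sigma'\simeq0$, we obtain successively
\begin{align*}
p\cdot\nt\sigma&\simeq-\sigma\dvt p\simeq3\sigma^2,\\
p'\cdot\nt\sigma&\simeq(\sigma'-\sigma)\dvt p\simeq3\sigma^2-\sigma'^2,\\
p\cdot q&\simeq\tfrac32\sigma^2-3|p|^2,\\
\langle(T^\circ)',P\rangle&\simeq q\cdot(p'-p)\simeq3|p|^2-|p'|^2-\tfrac12\sigma'^2 .
\end{align*}
Next we use the Weitzenb\"ock formulas on a surface for one-forms and for trace-free symmetric tensors. Their curvature terms are multiples of $K|p|^2$ and $K|T^\circ|^2$. The first is $O(S|\cD|^2)$, and the second is $\simeq0$ by \eqref{Kest}. Thus
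\begin{align*}
|\nt p|^2\simeq2|P|^2&\simeq(\dvt p)^2+(\curl p)^2\simeq\sigma'^2+9\sigma^2+(\curl p)^2,\\
|\nt T^\circ|^2\simeq2|q|^2&\simeq\tfrac12|\nt\sigma|^2+2|p'|^2+18|p|^2+2\sigma'^2-24\sigma^2 .
\end{align*}
Substitution in \eqref{Q1} yields
\begin{align*}
Q&\simeq|(T^\circ)'|^2+4|P|^2+4|p'|^2+\tfrac72\sigma'^2+2|\nt\sigma|^2-42\sigma^2\\
&\simeq|(T^\circ)'-P|^2+2\big|\nt\sigma-p'-\tfrac32p\big|^2+\tfrac32\big((\curl p)^2+|p|^2+\sigma^2\big).
\end{align*}
The second line is checked by expanding the squares and using the same identities.

This bounds $\int(|p|^2+\sigma^2)$ by a multiple of $\int Q+C\cN$. The same bound follows for $\int|\hn E|^2$ from \eqref{Q1}, and then for $\int|\hn B|^2$ by integrating \eqref{Bineq}. Since $a=-\sigma-H'$ and $2K=\tilde s-\sigma+2a+H'$, we conclude that
\[
\int Q\ge c\int|\cD|^2-C\cN .
\]
For every $\kappa>0$ we have $|\theta||\cD|^2\le(\kappa+\kappa^{-3}\theta^4)|\cD|^2\le\kappa|\cD|^2+C\kappa^{-3}S^2\Phi^2$. Hence, for small $S$,
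\[
C\cN\le\tfrac12c\int|\cD|^2+C'\int(\cT^2+S^2\Phi^2)
\]
with an absolute constant $C'$. Take $\gamma=\max(C',1)$.
\end{proof}

From now on $V$ is the potential \eqref{V}. We fix $\eta$ so small that $\|\beta\Psi\|_{C^1}\le\frac1{20}$, and that $\beta$ times the last term in Lemma~\ref{curvlemma} is absorbed by Lemma~\ref{groundlemma}. We fix $\delta$ and let $\alpha$ range over a bounded set. The smallness of $S$, and the constants in $O(\cdot)$, may now depend on $\delta$ and on this set. For small $S$ we have $\|V\|_{C^1}\le\frac1{10}$, and the two lemmas give
\begin{equation}\label{coercive}
\int\Delta U+\beta\int(-\Box\Psi-F_*)\ge c\int\big(\Phi^2+S^{-2}|\cD|^2\big).
\end{equation}

\medskip
\noindent{\bf Reduction of the linear terms.}
The terms which remain are linear in $\cD$, so \eqref{coercive} cannot absorb them. Set
\[
\Theta=\Phi+S^{-1}|\cD|+|\tilde\lambda-\lambda_*|,\qquad \cE=\iota+\int\Theta^2 .
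\]
For a function $F$ and a vector $v\in\RR^2$, we write $F\sim v$ if
\begin{equation}\label{sim}
\int F=v_1(S,\alpha)\int a+v_2(S,\alpha)\int a'+O(S\cE).
\end{equation}
Here the coefficients must be independent of the manifold, the metric and $\iota$, be continuous in $\alpha$, and converge to $v$ as $S\to0$, uniformly for bounded $\alpha$.

\begin{lemma}\label{reduce}
We have
\[
a\sim(1,0),\quad H'\sim(0,\tfrac12),\quad \sigma'\sim(0,-1),\quad \tau'\sim(0,-2).
\]
The other five expressions in \eqref{forms}, as well as $\theta K$ and $\theta H'$, are $\sim(0,0)$. Let $v(\ell_j)$ denote the vector just assigned to $\ell_j$. Then a null function satisfies $F\sim\sum F_j(0)v(\ell_j)$, and a cubic null function satisfies $b_*^{-1}F\sim\sum\frac{dF_j}{db}(0)\,v(\ell_j)$.
\end{lemma}

\begin{proof}
We first use the ground state equation to compare $b$ with $b_*$. From \eqref{structure},
\begin{equation}\label{invariants}
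\begin{aligned}
s&=2b-3a-2H'+2K,\\
|E|^2&=4b+Hb'+2b(\sigma+2K)+O(|\cD|^2),\\
\det E&=-2b(1-b)\sigma+O(S|\cD|^2).
\end{aligned}
\end{equation}
So \eqref{U} takes the form
\begin{equation}\label{Uexp}
U=\Lambda(b)-\tilde\lambda-\beta Hb'+u_1(b)a+u_2(b)H'+u_3(b)K+O(S^{-2}|\cD|^2).
\end{equation}
The $u_i$ are polynomials determined by the parameters, with $u_i=O(1)$ and $du_i/db=O(S^{-2})$ for $b=O(S^2)$. In particular $\Lambda(b)-\Lambda(b_*)=O(\Theta)$. Since $d\Lambda/db\le-3\beta$ for $b\ge0$, we obtain the pointwise bounds
\begin{equation}\label{freeze}
b-b_*=O(S^2\Theta),\qquad H-H_*=O(S\Theta),\qquad\text{where } H_*=\sqrt{4-2b_*}.
\end{equation}

By \eqref{Kest}, $\int K$ and $\int\theta K$ are $O(S\cE)$. By \eqref{parts}, so are $\int\dvt p$ and $\int\langle B^\circ,\nt p\rangle$. By \eqref{parts} and \eqref{freeze},
\[
\int\theta H'=\int(\theta^2-\theta')(H-H_*)=O(S\cE),\qquad
\int\theta b'=\int(\theta^2-\theta')(b-b_*)=O(S^2\cE).
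\]
Now linearize $\Lambda$ at $b_*$ in \eqref{Uexp}, and freeze the other coefficients at $b_*$ and $H_*$. By \eqref{freeze} the total remainder is $O(\Theta^2)$. Multiply by the bounded function $\theta$ and integrate. We have $\int\theta U=O(\cE)$ by Lemma~\ref{groundlemma}, and $\int\theta(\tilde\lambda-\lambda_*)=\int\tilde\lambda'=O(\iota)$. What is left is
\[
\frac{d\Lambda}{db}(b_*)\int b'+u_1(b_*)\int a'=O(\cE).
\]
Division by the first coefficient, which has size $S^{-2}$, shows that $b'\sim(0,0)$.

The claims for $H'$, $\sigma'$ and $\tau'$ now follow from \eqref{structure}, \eqref{freeze} and the identities
\[
HH'=a'-b',\qquad \int\sigma'=\int\theta\sigma,\qquad \int\tau'=\int\theta\tau .
\]
For the last expression in \eqref{forms}, use $\int b''=\int\theta b'$ and
\[
\langle B^\circ,T'\rangle=-\tfrac12b''-\tfrac12Hb'-bH'+|(B^\circ)'|^2 .
\]

Finally, apply Lemma~\ref{taylor}. Replacing $F_j(b)$ by $F_j(b_*)$ makes an error $O(S^3\Theta^2)$. The Taylor remainder is $O(S^2\Theta^2)$ in general, and $O(S^3\Theta^2)$ when $F$ is cubic. Since $b_*=\delta S^2$, both assertions about null functions follow.
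\end{proof}

The next lemma explains the first two terms of $V$.

\begin{lemma}\label{two}
We have $\Box s\sim(12,4)$ and $b_*^{-1}\Box\det E\sim(-8,-4)$.
\end{lemma}

\begin{proof}
By \eqref{evols} and \eqref{invariants}, the expression $\sum F_j(0)\ell_j$ for $F=\Box s$ is $12a+8H'-8K+4b'$. This proves the first claim.

The function $\Box\det E$ is null and cubic. By \eqref{evolE}, it equals
\[
6\det E-2s\tr\cof E-2\textstyle\sum_i\langle E,\cof\nabla_iE\rangle
\]
up to terms of degree four, where $\cof$ is the cofactor matrix. By Lemma~\ref{reduce}, we need only its terms of degree three which are linear in $\cD$, and among these we may drop the ones containing $\nt p$. To this accuracy $\det E=\sigma\det T$ and $\tr\cof E=\det T$. By \eqref{nablaE}, the only relevant entries of $\nabla_XE$ are the mixed ones, $-(T-\sigma I)X$. Hence
\[
-\textstyle\sum_i\langle E,\cof\nabla_iE\rangle=\tr\big((\cof T)(T-\sigma I)^2\big)=(\tau-4\sigma)\det T
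\]
to the same accuracy. The total is
\[
\big(6\sigma-2(\tau+\sigma)+2(\tau-4\sigma)\big)\det T=-4\sigma\det T,
\]
whose leading term is $8b\sigma$. Since $\sigma=-a-H'\sim(-1,-\frac12)$, the second claim follows.
\end{proof}

\noindent{\bf Conclusion of the construction.}
Suppose now that the metric is $g(t)$, for a flow as in Proposition~\ref{barrier} and some $t>t_0$. Keep $\phi$ fixed, and let $\mathcal R(t')$ be its Rayleigh quotient for $-\Delta+V$ at time $t'$. We have $\partial_t\,dV=-s\,dV$ and $\partial_t|\nabla\phi|^2=2E(\nabla\phi,\nabla\phi)$. By \eqref{ground}, $|\nabla\phi|^2+(V-\tilde\lambda)\phi^2=\frac12\Delta\phi^2$. Therefore $\mathcal R(t)=\lambda+O(\iota)$ and
\[
\frac{d\mathcal R}{dt'}(t)=\int\big(\tfrac12E(\nabla f,\nabla f)-\tfrac12\Delta s+\Delta V+\Box V\big)+O(\iota).
\]
Using \eqref{U} to eliminate $\Delta V$, we rewrite this as
\begin{equation}\label{derivative}
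\frac{d\mathcal R}{dt'}(t)=\int\Delta U+\beta\int(-\Box\Psi-F_*)+\int J+O(\iota),
\end{equation}
where
\begin{align*}
J&=\tfrac12E(\nabla f,\nabla f)-\Delta Y+\beta F_*+\alpha_1\Box s+\alpha_2\,b_*^{-1}\Box\det E,\\
Y&=\tfrac12s+\tfrac14H^2+\tfrac12H'-1-\tfrac12b_*=\tfrac12(b-b_*)-a-\tfrac12H'+K .
\end{align*}

We apply Lemma~\ref{reduce} to each term of $J$. By \eqref{freeze},
\[
\tfrac12E(\nabla f,\nabla f)=\tfrac12H_*^2\sigma+H_*\theta\sigma+O(S\Theta^2)\sim(-2,-3).
\]
Since $Y=O(S\Theta)$, formula \eqref{lap} gives $\int\Delta Y=H_*\int\theta Y+O(S\cE)$, so $\Delta Y\sim(0,-2)$. Also $\beta F_*=\eta\delta\,b_*^{-1}F_*\sim\eta\delta v_*$ for a fixed vector $v_*$. With Lemma~\ref{two}, this gives
\[
J\sim(-2,-1)+\eta\delta v_*+\alpha_1(12,4)+\alpha_2(-8,-4).
\]
The right side is an invertible affine function of $\alpha$. Let $\alpha$ range over the closed unit disk centered at its zero. The coefficients of $J$ in \eqref{sim} are continuous in $\alpha$ and converge to this affine function uniformly on the disk. By Brouwer's theorem, for every small $S$ they both vanish at some point $\alpha(\delta,S)$ of the disk. This point depends on neither the flow, the time, nor $\iota$, and for it
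\[
\int J=O(S\cE).
\]

Insert this and \eqref{coercive} in \eqref{derivative}. For small $S$ we obtain
\[
\frac{d\mathcal R}{dt'}(t)\ge-(\lambda-\lambda_*)^2-O(\iota).
\]
The second derivative of $\mathcal R$ is bounded independently of $\iota$, and $\lambda(g(t-y))\le\mathcal R(t-y)$ for small $y>0$. Letting $\iota\to0$ with $y$ fixed gives
\[
\lambda(g(t-y))\le\lambda(g(t))+y\,\big(\lambda(g(t))-\lambda_*\big)^2+C(g)y^2 .
\]
Since $\partial_tg$ and $\partial_tV$ are bounded, $\lambda(g(t))$ is Lipschitz in $t$. We have shown that
\[
\frac{d\lambda}{dt}\ge-(\lambda-\lambda_*)^2
\]
almost everywhere. Thus, while $\lambda>\lambda_*$, the function $(\lambda-\lambda_*)^{-1}$ grows at most linearly, and $\lambda$ cannot reach $\lambda_*$. This proves Proposition~\ref{barrier}, and with it Theorem~\ref{thmA}. \qed

\section{Applications}\label{sec:app}

\subsection{Manifolds of finite volume}

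\begin{proof}[Proof of Theorem~\ref{thmB}]
By Theorem~\ref{thmA} and \eqref{short}, $|E|\le C\vep$ for all time, and the derivatives of $E$ are bounded for $t\ge1$. Each $g(t)$ is complete and has finite volume, so we may integrate by parts. Koiso's formula gives
\[
\int|\nabla E|^2\,dV=\int\big(\tfrac12|d^\nabla E|^2+|\dv E|^2+3|E|^2-s^2+E*E*E\big)\,dV,
\]
where $(d^\nabla E)_{ijk}=\nabla_iE_{jk}-\nabla_jE_{ik}$. By \eqref{evols}, if $\vep_1$ is small then
\[
\frac d{dt}\int|E|^2\,dV\le-(2-C\vep)\int|E|^2\,dV\le-\int|E|^2\,dV .
\]
Hence $\int|E(t)|^2\,dV\le C\vep^2e^{-t}\vol_{g_0}M$.

Let $v(x,t)$ be the volume of the unit ball about $x$ at time $t$, and put $v(x)=v(x,0)$. The metrics $g(t)$ and $g_0$ differ by a factor of at most $e^{C\vep t}$, so volume comparison gives $v(x,t)\ge c\,e^{-C\vep t}v(x)$. Suppose that some point of $M$ has $N$ preimages in the unit ball about a lift $\tilde x$ of $x$. Then every point of $B(x,1)$ has at least $N$ preimages in $B(\tilde x,3)$, so $N\le C/v(x,t)$. Interior $L^2$ estimates for \eqref{evolE} on the universal cover now give, for $t\ge2$ and small $\vep_1$,
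\begin{equation}\label{decay}
|\nabla^kE|(x,t)\le C_k\,\vep\,\Big(\frac{\vol_{g_0}M}{v(x)}\Big)^{1/2}e^{-t/4}.
\end{equation}
It follows that $g(t)$ converges smoothly and exponentially fast on compact sets to a metric $g_\infty$ with $E=0$. Integrating in time the smaller of $C\vep$ and the right side of \eqref{decay} gives the distortion bound of the theorem, for every $g(t)$ as well as for $g_\infty$.

It remains to prove that $g_\infty$ is complete when $M$ is noncompact. Since the volume is finite, $v(x)\to0$ as $x$ leaves compact sets. When $v(x)$ is small, there is a noncontractible loop through $x$ of $g_0$-length at most $Cv(x)^{1/3}$, and $v$ is comparable to $v(x)$ along it. By the distortion bound, its $g(t)$-length is at most $C(g_0)v(x)^{1/4}$ for every $t$, if $\vep_1$ is small. So the injectivity radius of $g(t)$ tends to zero at infinity, uniformly in $t$.

At a fixed point $x_0$, the injectivity radius is bounded below uniformly in $t$, again by the distortion bound. By \cite{CGT} it is then bounded below on $B_{g(t)}(x_0,R)$, for each $R$, uniformly in $t$. These balls therefore lie in a compact set which depends only on $R$. A path from $x_0$ of $g_\infty$-length less than $R$ must stay in this set, because each compact initial segment has $g(t)$-length less than $R$ for large $t$. Thus $g_\infty$ is complete.
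\end{proof}

\subsection{Spaces of pinched metrics}

\begin{proof}[Proof of Theorem~\ref{thmC}]
On a closed manifold, the flow depends continuously on its initial metric over finite time intervals. The bound \eqref{decay} is locally uniform in $g_0$. Hence $(g_0,t)\mapsto g(t)$ is continuous on $\mathcal P_\vep(M)\times[0,\infty]$. By Theorem~\ref{thmA} it takes values in $\mathcal P_{C_0\vep}(M)$. By Theorem~\ref{thmB}, at $t=\infty$ it takes values in the space $\mathcal P_0(M)$ of hyperbolic metrics. Gabai \cite{Gabai} proved that the space of hyperbolic metrics on a closed orientable hyperbolic three-manifold is contractible, and this completes the proof.
\end{proof}

\end{document}
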